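\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\sW}{\mathsf W}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Topological recursion and twisted Hurwitz numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
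Twisted Hurwitz numbers count ribbon decompositions of surfaces,
orientable or not. Burman and Fesler wrote their generating function as
an infinite sum of zonal polynomials. We prove that its part with a given
genus and number of boundary components has a closed form on the Lambert
curve, and that these parts obey a topological recursion. The same is
proved for two-part $b$-Hurwitz numbers, for every $b$, and with the
exponential weight multiplied or replaced by a generic rational function.
For $b\ne0$ such a recursion was known only on spectral curves of degree
two; here the degree is arbitrary and may be infinite.
\end{abstract}

\maketitle

\section*{Introduction}

A compact surface with boundary can be assembled from disks by attaching
ribbons one after another, with or without a twist. Start with
$|\lambda|$ numbered disks, each with a marked boundary point, and attach
$m$ ribbons at the marked points. The \emph{twisted Hurwitz number}
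$h^\sim_{m,\lambda}$ of Burman and Fesler \cite{BF} is $1/|\lambda|!$
times the number of ways to do it so that the boundary components carry
$\lambda_1,\dots,\lambda_n$ marked points. In \cite{BF} these numbers are
related to factorizations in the symmetric group and to the
non-orientable coverings of Chapuy and Do\l\k ega \cite{CD}, and are
expressed through the zonal polynomials $J^{(2)}_\lambda$:
\begin{equation}\label{Eq:BF}
 \HH^\sim(\beta,p)=\sum_{m,\lambda}h^\sim_{m,\lambda}\frac{\beta^m}{m!}p_\lambda
 =\sum_\lambda e^{2\beta\sum_i\lambda_i(\lambda_i-i)}\,
 \frac{2^{|\lambda|}J^{(2)}_\lambda(p)}{j^{(2)}_\lambda}.
\end{equation}
Here $j^{(\alpha)}_\lambda$ is the squared norm of the Jack polynomial
$J^{(\alpha)}_\lambda$. Formula \eqref{Eq:BF} mixes surfaces of all
topological types, and a single number requires all the zonal polynomials
of degree $|\lambda|$. Our aim is to compute the numbers one topological
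type at a time, in all degrees at once.

We do it in the generality of \cite{CD}. Fix $b>-1$, put $\alpha=1+b$,
and fix
\[
 S(z)=q_1z+\dots+q_dz^d,\quad q_d\ne0,\qquad
 G(y)=e^{\gamma y}G_0(y),\quad\gamma\in\{0,1\},
\]
where $G_0$ is rational and $G_0(0)=1$. (Other values of $\gamma$ reduce
to these by rescaling.) The box in row $i$ and column $j$ has content
$c=\alpha(j-1)-(i-1)$. Omitting the superscript $\alpha$, define the
\emph{weighted $b$-Hurwitz numbers} $H_g$, $g\in\frac12\mathbb Z_{\ge0}$,
by
\begin{gather}
 \HH=\sum_\lambda\frac{J_\lambda(p)J_\lambda(q/\hbar)}{j_\lambda}
 \prod_{s\in\lambda}G(\hbar c(s)),\label{Eq:DefH}\\
 \alpha\log\HH=\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\sum_{k_1,\dots,k_n\ge1}
 H_g(k_1,\dots,k_n)\,p_{k_1}\dots p_{k_n},\notag
\end{gather}
and put $F_{g,n}=\sum H_g(k_1,\dots,k_n)x_1^{k_1}\dots x_n^{k_n}$. The
weight $G=e^y$ gives the two-part (double) $b$-Hurwitz numbers, with the
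second partition recorded by the $q_k$. If also $S=z$ and $b=1$, then
$\HH$ is \eqref{Eq:BF} with $\beta=\hbar/2$ and $p_k$ replaced by
$p_k/(2\hbar)^k$. In this case
\begin{equation}\label{Eq:Twisted}
 H_g(\lambda)=\frac{2^{1-m-|\lambda|}\,|\Aut\lambda|}{m!}\,h^\circ_{m,\lambda},
 \qquad m=2g-2+n+|\lambda|,
\end{equation}
where $h^\circ_{m,\lambda}$ is the contribution of connected surfaces to
$h^\sim_{m,\lambda}$.

The answer is given on the \emph{spectral curve}
\begin{equation}\label{Eq:Curve}
 y=S(z),\qquad x=z/\phi(z),\qquad\text{where }\phi=G\circ S.
\end{equation}
For twisted Hurwitz numbers it is the Lambert curve $x=ye^{-y}$. We prove
that $x_1\,\partial F_{g,n}/\partial x_1$ is a rational function of the
$z_i$ and $x_i=x(z_i)$ (Theorem \ref{Th:Closed}). The main result,
Theorem \ref{Th:TR}, is a residue formula that computes
$d_1\dots d_nF_{g,n}$ from the functions with smaller $2g-2+n$. Its shape
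does not depend on $G$ and $S$. For $G=e^y$ it holds with no assumption
on $S$; in general it needs a mild condition on the zeros and poles of
$G_0$.

For $b=0$ the formula is the topological recursion of Eynard and Orantin
\cite{EO}. That classical Hurwitz numbers satisfy it was conjectured in
\cite{BM} and proved in \cite{EMS}; weighted numbers were treated in
\cite{ACEH,BDKS}. For $b\ne0$ a refined recursion was constructed by
Kidwai and Osuga \cite{KO}, following \cite{CE}, for curves on which $x$
has degree $2$. The work closest to ours is by Chidambaram, Do\l\k ega
and Osuga. They ask in \cite{CDO1} which recursion governs weighted
$b$-Hurwitz numbers, and answer in \cite{CDO2} for $S=z$ and four
families of rational weights with $\deg x=2$. They note that their method
gives analytic continuation for any rational weight, but leave the
recursion in higher degree, including its definition, open. On the
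Lambert curve $x$ has infinite degree. Other work following \cite{BF}
concerns a direct correspondence with coverings \cite{BF2}, tropical
models and piecewise polynomiality \cite{HM,FHKM}.

There are three sections. In Section \ref{Sec:Alg} we derive a loop
equation for $\HH$. In Section \ref{Sec:Curve} we solve it on the
spectral curve and show that any $r$ sheets of the curve satisfy an
equation of order $r$ of their own (Theorem \ref{Th:Local}). This is the
step that removes the restriction on the degree. In Section \ref{Sec:TR}
we deduce the recursion and give explicit formulas.

\section{Algebraic model and the loop equation}\label{Sec:Alg}

\subsection{Algebraic preliminaries}

Let $\Lambda=\CC[p_1,p_2,\dots]$ and $V=\Lambda[x]$, graded by
$\deg p_k=k$, $\deg x=1$. Put $p_k^\perp=\alpha k\,\partial/\partial p_k$.
We use three standard facts \cite{Mac}. First, $J_\lambda$ is an
eigenvector of
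\[
 \Delta=\frac1{2\alpha}\sum_{i,j\ge1}\bigl(p_ip_jp_{i+j}^\perp+
 p_{i+j}p_i^\perp p_j^\perp\bigr)+\frac b{2\alpha}\sum_{k\ge1}(k-1)p_kp_k^\perp
\]
with the eigenvalue $c(\lambda)=\sum_{s\in\lambda}c(s)$. (For $b=1$,
$2\Delta$ is the twisted cut-and-join operator of \cite{BF}.) Second,
$p_1J_\mu$ is a linear combination of the $J_{\mu+s}$, where $s$ runs
over the boxes addable to $\mu$. Third,
\begin{equation}\label{Eq:Cauchy}
 E:=\exp\sum_k\frac{p_kq_k}{\alpha\hbar k}
 =\sum_\lambda\frac{J_\lambda(p)J_\lambda(q/\hbar)}{j_\lambda}.
\end{equation}

The \emph{Lax operator} of Nazarov and Sklyanin \cite{NS} acts on $V$ by
\[
 L(x^mf)=bm\,x^mf+\sum_{k\ge1}x^{m+k}p_k^\perp f+\sum_{k=1}^mx^{m-k}p_kf,
 \qquad f\in\Lambda.
\]
Define $\tr:xV\to\Lambda$ by $\tr(x^mf)=p_mf$. Then, as operators on $V$,
\begin{equation}\label{Eq:Lx}
 Lx=x(L+b)+\tr x.
\end{equation}

\begin{theorem}[Mickler and Moll \cite{MM}, main theorem]\label{Th:MM}
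One has $V=\bigoplus_\lambda V_\lambda$, where
$V_\lambda=\CC[L]J_\lambda$. The spectrum of $L$ on $V_\lambda$ is
simple. There is a basis $\psi_\lambda^s$ of $V_\lambda$, indexed by the
boxes addable to $\lambda$, such that
$L\psi_\lambda^s=c(s)\psi_\lambda^s$ and $\psi_\lambda^s|_{x=0}=J_\lambda$.
\end{theorem}

\begin{lemma}\label{Lm:Pieri}
$x\psi_\mu^s\in V_{\mu+s}$.
\end{lemma}

\begin{proof}
We first recover a commutation relation from \cite{CD}. Extend $\Delta$
to $V$ by
\[
 \Delta(x^mf)=x^m\Delta f+b\tbinom m2x^mf+m\sum_{k\ge1}x^{m+k}p_k^\perp f
 +\sum_{k=1}^m(m-k)x^{m-k}p_kf,
\]
so that $\Delta x=x(\Delta+L)$. On $\Lambda$ one has
\begin{align*}
 [\Delta,p_m]&=b\tbinom m2p_m+m\textstyle\sum_kp_{m+k}p_k^\perp
 +\frac m2\sum_{i+j=m}p_ip_j,\\
 [p_m^\perp,\Delta]&=b\tbinom m2p_m^\perp+m\textstyle\sum_kp_kp_{m+k}^\perp
 +\frac m2\sum_{i+j=m}p_i^\perp p_j^\perp.
\end{align*}
The first identity says that $\Delta\tr=\tr\Delta$ on $xV$, and the
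second, that $[\Delta,L]$ vanishes on $\Lambda$. Now \eqref{Eq:Lx} gives
$[\Delta,L]x=x[\Delta,L]$, so $[\Delta,L]=0$ on $V$. Consequently
$[\Delta,\tr xL^k]=\tr xL^{k+1}$ on $\Lambda$, and
\[
 \tr xP(L)J_\mu=P(\Delta-c(\mu))\,p_1J_\mu
\]
for every polynomial $P$.

Choose $P$ with $P(L)J_\mu=\psi_\mu^s$. It vanishes at the contents of
the other addable boxes, so $\tr x\psi_\mu^s\in\CC J_{\mu+s}$. Let $v$ be
the component of $x\psi_\mu^s$ in $V_\lambda$, where $\lambda\ne\mu+s$.
Then $Lv=(c(s)+b)v$ by \eqref{Eq:Lx}, and $v|_{x=0}=0$. By Theorem
\ref{Th:MM}, $v=0$.
\end{proof}

\subsection{The loop equation}

We now allow power series in $x,p$ with coefficients in $\CC((\hbar))$.
Let $\GG$ act on $V_\lambda$ as multiplication by
$\prod_{s\in\lambda}G(\hbar c(s))$; thus $\HH=\GG E$. The operator $\GG$
commutes with $L$ and with the substitution $x=0$, and hence with $\tr$,
because $\tr v=(Lv)|_{x=0}$ for $v\in xV$. By Lemma \ref{Lm:Pieri},
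\begin{equation}\label{Eq:Gx}
 \GG x=x\,G(\hbar L)\,\GG.
\end{equation}
Put
\[
 W=\hbar\sum_{k\ge1}x^kp_k^\perp\log\HH,\qquad
 \hat y=W+\hbar L,\qquad \hat z=x\,G(\hat y),\qquad
 \Phi f=\HH^{-1}\GG(Ef).
\]
In the \emph{argument} of $\Phi$ we write $z$ instead of $x$ and $L_z$
instead of $L$. Put also $\sy=S(z)+\hbar L_z$.

\begin{proposition}\label{Pp:Loop}
One has $\Phi1=1$, $\Phi\sy=\hat y\Phi$, $\Phi z=\hat z\Phi$, and
\begin{equation}\label{Eq:PhiMon}
 \Phi(z^{k_0}p_{k_1}\dots p_{k_m})=
 \hat z^{k_0}\tr\hat z^{k_1}\dots\tr\hat z^{k_m}1.
\end{equation}
The series $W$ lies in $\CC[[x,\hbar,\hbar p_1,\hbar p_2,\dots]]$ and
satisfies the \emph{loop equation}
\begin{equation}\label{Eq:Loop}
 W=S(\hat z)1.
\end{equation}
\end{proposition}

\begin{proof}
As operators, $\HH^{-1}\hbar L\HH=\hat y$ and $E^{-1}\hbar L_zE=\sy$.
Together with \eqref{Eq:Gx} this gives the intertwining relations.
Formula \eqref{Eq:PhiMon} follows because $p_kf=\tr z^kf$ for
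$f\in\Lambda$ and $\Phi$ commutes with $\tr$. Next,
$W=\hat y1=\Phi\sy1=\Phi S(z)=S(\hat z)1$. The part of degree $N$ of
$S(\hat z)1$ involves only parts of $W$ of smaller degree, and $\hbar L$
preserves the ring in question. So $W$ lies in this ring by induction
on $N$.
\end{proof}

For $S=z$ and rational $G$, constraints of this kind were found in
\cite{CDO1}.

\section{Spectral curve: an analytic model}\label{Sec:Curve}

\subsection{General definitions}

From now on $x$ and $y$ are the functions \eqref{Eq:Curve} on
$\Sigma=\{z\in\CC:\phi(z)\ne0,\infty\}$, and $x_i=x(z_i)$, $y_i=y(z_i)$.
Since $z=xG(y)$, the map $(x,y):\Sigma\to\CC^2$ is an injective
immersion. Put
\[
 Q=1-\frac{z\phi'}{\phi},\qquad D=x\frac{d}{dx}=\frac zQ\,\frac d{dz}.
\]
The function $Q$ is rational, and its zeros in $\Sigma$ are the critical
points of $x$. Square brackets denote divided differences:
$x[u,v]=(x(u)-x(v))/(u-v)$, $x[u,u]=x'(u)$. For $I=(z_1,\dots,z_n)$ put
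$\delta(I)=\prod_{i\le j}x[z_i,z_j]$. It vanishes exactly when some $z_i$
is critical, or $x_i=x_j$ with $z_i\ne z_j$.

Let $\Omega\subset\Sigma$ be open, possibly disconnected. A function on
$\Omega^n$ is \emph{admissible} if its product with some power of
$\delta$ is holomorphic. An admissible function on $\Sigma^n$ is
\emph{elementary} if it is rational in the $z_i$ and $x_i$.

\begin{definition}
A \emph{family} on $\Omega$ is a series $f=\sum_{k\ge0}\hbar^kf^{(k)}$,
where each $f^{(k)}$ is a sequence of admissible functions
$f^{(k)}(z|z_1,\dots,z_n)$, $n\ge0$, symmetric in $z_1,\dots,z_n$. These
functions are its \emph{components}, $z$ is the \emph{root}, and the
$z_i$ are the \emph{spectators}. Families are multiplied by the rule
$(ff')(z|I)=\sum_{J\subset I}f(z|J)f'(z|I\setminus J)$. A function of $z$
is regarded as a family without spectators.
\end{definition}

We encode series in $x,p$ by formal families at the origin:
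\[
 x^{k_0}p_{k_1}\dots p_{k_n}\mapsto
 x^{k_0}\sum_{\sigma\in S_n}x_{\sigma(1)}^{k_1}\dots x_{\sigma(n)}^{k_n}.
\]
This respects products, and
$W(z|I)=\sum_g\hbar^{2g+|I|}DF_{g,|I|+1}(z,I)$. The operators become
$(\tr f)(z|I)=\sum_jf(z_j|I\setminus z_j)$ and
\begin{multline}\label{Eq:LFam}
 (Lf)(z|I)=bDf(z|I)+\alpha D_uf(z|u,I)\big|_{u=z}\\
 +\sum_j\frac{x_j}{x-x_j}\bigl(f(z|I\setminus z_j)-f(z_j|I\setminus z_j)\bigr).
\end{multline}
Arguments of $\Phi$ are encoded in the same way with $z,z_i$ in place of
$x,x_i$. So $L_z$ is given by \eqref{Eq:LFam} with $z$, $z_j$, $z\,d/dz$
in place of $x$, $x_j$, $D$. Unlike $L$, it preserves holomorphic
families on every $\Omega$.

\begin{definition}
A $\CC[[\hbar]]$-linear operator $A$ on families is \emph{local} if each
component of $Af$ is a fixed finite sum of terms, each obtained from a
component of $f$ by finitely many of the following operations: adding,
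renaming or identifying variables; taking a divided difference in one
variable; multiplying by an elementary function.
\end{definition}

Derivatives are included, being divided differences on the diagonal. All
these operations preserve admissible functions, and also elementary ones
(for identification of variables use l'H\^opital's rule). So a local
operator acts on families on every $\Omega$, compatibly with restriction.
The operators $L$, $L_z$ and $\tr$ are local.

Let $A=a+A'$, where $a$ is a holomorphic function of the root, and $A'$
is divisible by $\hbar$ and built from local operators and
multiplications by families. For $\psi$ holomorphic on $a(\Omega)$ put
\begin{equation}\label{Eq:Calc}
 \psi(A)=\oint\frac{\psi(\xi)}{\xi-A}\,\frac{d\xi}{2\pi i},\qquad
 \frac1{\xi-A}=\sum_{m\ge0}\frac1{\xi-a}\Bigl(A'\frac1{\xi-a}\Bigr)^m.
\end{equation}
Here we work on an arbitrary relatively compact $\Omega_1\subset\Omega$,
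and the contour bounds a neighbourhood of $a(\overline\Omega_1)$ in the
domain of $\psi$. By the resolvent identity, $\psi\mapsto\psi(A)$ is
multiplicative. If $A'$ preserves holomorphic families on open subsets of
$\Omega$, then so does $\psi(A)$. If $a(0)=0$, then near the origin
$\psi(A)$ is the result of substituting $A$ into the Taylor series of
$\psi$.

\begin{lemma}\label{Lm:Local}
\begin{enumerate}
\item If $A'$ is local and divisible by $\hbar$, then $G(y+A')$ and its
inverse are local.
\item A local operator vanishing on $\CC[z,p_1,p_2,\dots]$ vanishes on
all families.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The rule
\[
 \Bigl(\frac f{\xi-a}\Bigr)[u,v]=\frac{f[u,v]}{\xi-a(u)}
 +\frac{a[u,v]\,f(v)}{(\xi-a(u))(\xi-a(v))}
\]
lets us postpone all the multiplications involving $\xi$. So for
elementary $a$ and local $A'$, a component of $(\xi-A)^{-1}f$ is a finite
sum of local expressions in $f$ independent of $\xi$, multiplied by
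products $\prod_l(\xi-a(u_l))^{-1}$, where each $u_l$ is the root or a
spectator. Integration against $\psi(\xi)$ turns such a product into
$\psi[a(u_0),a(u_1),\dots]$. For $a=y$ and $\psi=G^{\pm1}$ this function
is elementary, because $G'/G$ is rational and $G(y_i)=z_i/x_i$.

(2) Take a point with nonzero coordinates where $\delta\ne0$. The value
of a component of $Af$ there depends only on finitely many jets of
components of $f$, at points made of the same coordinates. These jets can
be matched by polynomials that are symmetric in the spectators and
divisible by their product. Such polynomials encode the elements of
$\CC[z,p_1,p_2,\dots]$.
\end{proof}

\subsection{Closed form of the generating functions}

\begin{theorem}\label{Th:Closed}
For all $G$, $S$, $g$ and $n$ the series $x_1\,\partial F_{g,n}/\partial x_1$
is the expansion at the origin of an elementary function. Thus $W$ is a
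family on $\Sigma$. Its first terms are $W^{(0)}=y$ and
\begin{equation}\label{Eq:W1}
 W^{(1)}(z|\varnothing)=\frac{b\,z^2\phi''}{2\phi\,Q^2},\qquad
 W^{(1)}(z|z_1)=\frac{z_1}{Q(z)(z-z_1)}-\frac{x_1}{x-x_1}.
\end{equation}
\end{theorem}

\begin{proof}
Modulo $\hbar$, equation \eqref{Eq:Loop} reads $W^{(0)}=S(xG(W^{(0)}))$,
so $W^{(0)}=y$. Let $k\ge1$ and $W'\equiv W\bmod\hbar^k$. Put
$\hat y'=W'+\hbar L$ and $\hat z'=xG(\hat y')$. Multiplication by $W-W'$
commutes with functions of the root, so
\[
 S(\hat z)-S(\hat z')\equiv xS'(z)G'(y)(W-W')=(1-Q)(W-W')\mod\hbar^{k+1}.
\]
Hence \eqref{Eq:Loop} gives
\begin{equation}\label{Eq:Step}
 Q\cdot(W-W')^{(k)}=\bigl(S(\hat z')1-W'\bigr)^{(k)}.
\end{equation}
Take for $W'$ the truncation $W^{<k}=\sum_{l<k}\hbar^lW^{(l)}$. If it is
elementary, then $\hat z'$ is local by Lemma \ref{Lm:Local}, and so
$W^{(k)}$ is elementary.

For $k=1$ we have $W'=y$. For a function $f(z)$, the coefficient of
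$\hbar$ in $G(\hat y')f$ has the two components
\[
 bG'(y)Df+\tfrac b2G''(y)(Dy)f\quad\text{and}\quad
 \frac{x_1}{x-x_1}\bigl(G'(y)f(z)-G[y,y_1]f(z_1)\bigr).
\]
So the components of $QW^{(1)}$ are $\frac b2x\phi''Dz$ and
$\frac{xx_1}{x-x_1}(\phi'(z)-\phi[z,z_1])$, which is \eqref{Eq:W1}.
\end{proof}

By analytic continuation \eqref{Eq:Loop} holds on $\Sigma$. Therefore
\eqref{Eq:Step} holds for every family $W'\equiv W\bmod\hbar^k$ on any
$\Omega$.

\subsection{Local equations}

Put $\sx=z\,G(\sy)^{-1}$. This is a local operator; it preserves
holomorphic families, and $\sx\equiv x\bmod\hbar$.

\begin{lemma}\label{Lm:Phi}
$\Phi$ extends to a local operator such that $\Phi\sy=\hat y\Phi$ and
$\Phi\sx=x\Phi$. If $f$ does not depend on the root, then the components
of $\Phi f$ are admissible functions of the spectators alone.
\end{lemma}

\begin{proof}
Define
\[
 \Phi f=\sum_{m\ge0}\frac1{m!}\oint f(\xi_0|\xi_1,\dots,\xi_m)\,
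 \frac1{\xi_0-\hat z}\tr\frac1{\xi_1-\hat z}\dots\tr\frac1{\xi_m-\hat z}\,1\,
 \prod_{i=0}^m\frac{d\xi_i}{2\pi i},
\]
where each $\xi_i$ runs over small circles around the root and the
spectators. The operator $\tr$ raises the number of spectators by one,
and the coefficient of $\hbar^l$ in $\hat z$ lowers it by at most $l$. So
only the terms with $m\le n+k$ contribute to the component with $n$
spectators at $\hbar^k$. As in the proof of Lemma \ref{Lm:Local}(1), the
integrals are sums of iterated divided differences of components of $f$
with elementary coefficients. So $\Phi$ is local.

On polynomials this definition agrees with \eqref{Eq:PhiMon}. By Lemma
\ref{Lm:Local}(2), the relations $\Phi\sy=\hat y\Phi$ and
$\Phi z=\hat z\Phi$ hold on all families. Then \eqref{Eq:Calc} gives
$\Phi\sx=\hat z\,G(\hat y)^{-1}\Phi=x\Phi$. Finally, if $f$ does not
depend on $\xi_0$, the integral over $\xi_0$ removes the first resolvent,
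and every term with $m>0$ begins with $\tr$.
\end{proof}

\begin{theorem}\label{Th:Local}
Let $B\subset\CC$ be a finite union of disjoint open disks, and let
$\Omega\subset\Sigma$ be an open set such that $x:\Omega\to B$ is proper
and surjective. Let $r$ be the largest of its degrees over the disks.
Then on $\Omega$
\begin{equation}\label{Eq:Local}
 \hat y^{\,r}1=\sum_{l=0}^{r-1}\hat y^{\,l}a_l,
\end{equation}
where the families $a_l=a_l(x|I)$ have the following properties. They
depend on the root only through $x$. Their components become holomorphic
on $B\times\Omega^{|I|}$ after multiplication by a power of $\delta(I)$.
Over a disk where the degree is at most $l$, one has $a_l=0$.
\end{theorem}

The point is that the denominator $\delta(I)$ does not involve the root.

\begin{proof}
Since $(x,y)$ is an injective immersion, $y$ embeds every fibre of $x$,
taken with multiplicities, into $\CC$. So over a disk where the degree is
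$r'$, the functions $1,y,\dots,y^{r'-1}$ form a frame of the vector
bundle $x_*\mathcal O_\Omega$. Every holomorphic function on
$\Omega\times\Omega^n$ is therefore uniquely written as
$\sum_ly^le_l(x|I)$, where $e_l$ is holomorphic on $B\times\Omega^n$ and
vanishes over the disks of degree at most $l$.

Let $e(\xi|I)$ be a series in $\hbar$ with components holomorphic on
$B\times\Omega^{|I|}$. For fixed $\xi$ regard $e(\xi)$ as a family on
$\Omega$ independent of the root, and put
\[
 e(\sx)=\oint\frac1{\xi-\sx}\,e(\xi)\,\frac{d\xi}{2\pi i},
\]
with one circle close to the boundary of each disk. This is a holomorphic
family congruent to $e(x|I)$ modulo $\hbar$. The family $\sy^r1$ is
holomorphic too. So, by the previous paragraph, the equation
\[
 \sy^r1=\sum_{l<r}\sy^le_l(\sx)
\]
can be solved for holomorphic $e_l$, order by order in $\hbar$. Apply
$\Phi$ to it, and put $a_l(\xi)=\Phi(e_l(\xi))$. Being local, $\Phi$
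commutes with the contour integral. By Lemma \ref{Lm:Phi} the $a_l$ have
the required properties, and
\[
 \Phi\,e_l(\sx)=\oint\frac{a_l(\xi)}{\xi-x}\,\frac{d\xi}{2\pi i}=a_l(x).
\]
This proves \eqref{Eq:Local}.
\end{proof}

Equations \eqref{Eq:Local} play the role that the abstract loop equations
of \cite{BEO} play for $b=0$. They are also local counterparts of the
$\mathcal W$-constraints of \cite{CDO1}.

\section{Topological recursion and explicit formulas}\label{Sec:TR}

\subsection{The recursion}

For $I=(z_1,\dots,z_n)$ put $D_I=D_{z_1}\dots D_{z_n}$ and
\[
 \sW_g(I)=D_IF_{g,n}+\delta_{g,0}\delta_{n,2}\frac{x_1x_2}{(x_1-x_2)^2},\qquad
 \omega_{g,n}=\sW_g(I)\prod_i\frac{dx_i}{x_i}.
\]
By Theorem \ref{Th:Closed},
\begin{equation}\label{Eq:Init}
 \omega_{0,1}=y\,\frac{dx}x,\qquad
 \omega_{0,2}=\frac{dz_1\,dz_2}{(z_1-z_2)^2},\qquad
 \omega_{1/2,1}=-\frac b2\,d\log(\phi-z\phi').
\end{equation}

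Let $z$ and $\bar z$ be two different local branches of the inverse of
$x$; the bar does not mean complex conjugation. Put $\bar y=y(\bar z)$,
so that $\bar y\ne y$. The derivative $D$ acts on both $z$ and $\bar z$.

\begin{definition}\label{Df:KR}
Put $K_g=0$ for $g<0$ and $K_0(z,\bar z|\varnothing)=\bar y$. For
$g\ge0$, $2g+|I|>0$ put
\begin{align}
 R_g(z,\bar z|I)&=\alpha K_{g-1}(z,\bar z|z,I)+b\,DK_{g-1/2}(z,\bar z|I)\notag\\
 &\qquad+{\sum_{h,\,J\subset I}}'\ \sW_h(z,J)\,K_{g-h}(z,\bar z|I\setminus J),
 \label{Eq:R}\\
 K_g(z,\bar z|I)&=\sW_g(\bar z,I)-
 \frac{R_g(z,\bar z|I)-R_g(\bar z,z|I)}{y-\bar y}.\label{Eq:K}
\end{align}
Here $h=0,\frac12,\dots,g$, and the prime excludes
$(h,J)=(0,\varnothing)$ and $(g,I)$.
\end{definition}

Thus $R_g(z,\bar z|I)$ involves only the $\sW_h(\cdot,J)$ with
$2h+|J|<2g+|I|$. Lemma \ref{Lm:UT} below shows that the substitution of
$z$ for a spectator in \eqref{Eq:R} is legitimate.

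Call the pair $(G,S)$ \emph{regular} if all the zeros and poles of $\phi$
in $\CC$ are simple and, in case $x$ is rational with
$x(\infty)\ne0,\infty$, the point $\infty$ is not critical for $x$. The
pair $(e^y,S)$ is regular for every $S$. Call $I\in\Sigma^n$
\emph{generic} if the $x_j$ are distinct and differ from $0$, from the
critical values of $x$ and, for rational $x$, from $x(\infty)$.

\begin{theorem}\label{Th:TR}
Let $(G,S)$ be regular, $I=(z_1,\dots,z_n)$ generic, and $2g+n\ge2$. If
the critical points of $x$ in $\Sigma$ are simple, then
\begin{multline}\label{Eq:TR}
 \frac{Q(z_0)}{z_0}\,\sW_g(z_0,I)=
 \sum_{a:\,Q(a)=0}\Res_{z=a}\frac{R_g(z,\bar z|I)}{(z_0-z)(y-\bar y)}\,\frac{dx}x\\
 +\sum_{j=1}^n\ \sum_{\substack{a\ne z_j\\x(a)=x_j}}\Res_{z=a}
 \frac{R_g(z,\bar z|I)-R_g(\bar z,z|I)}{(z_0-z)(y-\bar y)}\,\frac{dx}x .
\end{multline}
Here $a\in\Sigma$. In the first sum $\bar z$ is the other branch near
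$a$, and in the second it is the branch near $z_j$. The second sum
converges absolutely.

For critical points of any order the same formula holds, with
$R_g/(y-\bar y)$ in the first sum replaced by the function
\eqref{Eq:Higher} below.
\end{theorem}

So the curve and the forms \eqref{Eq:Init} determine all the
$\omega_{g,n}$. For twisted Hurwitz numbers $b=1$, $\alpha=2$, $y=z$,
$x=ze^{-z}$, and the only critical point is $a=1$. For $b=0$, induction
shows that $K_g=\sW_g(\bar z,I)$ and that $R_g$ is symmetric in
$z,\bar z$. The second sum then disappears, and \eqref{Eq:TR} is the
recursion of \cite{EO}.

We first find the principal parts of $\sW_g$, and then show that nothing
else contributes.

\begin{lemma}\label{Lm:UT}
Let $\Omega$ be as in Theorem \ref{Th:Local}, of degree $2$ over a disk
$B_0$ and of degree $1$ over the others. Then Definition \ref{Df:KR}
makes sense for the two branches over $B_0$ and spectators in $\Omega$,
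and for $2g+|I|>0$
\begin{align}
 \sW_g(z,I)&=\frac{R_g(z,\bar z|I)+yU_g-T_g}{y-\bar y}\label{Eq:PP1}\\
 &=\frac{R_g(z,\bar z|I)-R_g(\bar z,z|I)}{y-\bar y}+U_g-\sW_g(\bar z,I),
 \label{Eq:PP2}
\end{align}
where $U_g$ and $T_g$ are functions of $x$ and $I$. If $2g+|I|\ge2$ and
$\delta(I)\ne0$, then $U_g$ is holomorphic in $x\in B_0$, and $T_g$ is
holomorphic away from the points $x_j$.
\end{lemma}

\begin{proof}
Take $a_0,a_1$ from \eqref{Eq:Local} and put $\kappa=a_1-W$. Since
$W=\hat y1$, the equation says that $\hat y\kappa=-a_0$. Define, for the
moment, $K_g$ and $T_g$ as the coefficients of $\hbar^{2g+|I|}$ in
\[
 D_I\kappa(z|I)\quad\text{and}\quad
 D_I\Bigl(-a_0(x|I)+\hbar\sum_j\frac{x_j}{x-x_j}\,\kappa(z_j|I\setminus z_j)\Bigr).
\]
Put $U_g=K_g+\sW_g(z,I)$. This is a coefficient of $D_Ia_1$, with
$xx_1/(x-x_1)^2$ added if $(g,|I|)=(0,1)$. So $U_g$ and $T_g$ have the
stated properties.

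Over $B_0$ we have $a_1^{(0)}=y+\bar y$, so $\kappa^{(0)}=\bar y$. Apply
$D_I$ to $\hat y\kappa=-a_0$, using \eqref{Eq:LFam} and
$D_{z_j}\frac{x_j}{x-x_j}=\frac{xx_j}{(x-x_j)^2}$. With $R_g$ given by
\eqref{Eq:R}, the result is
\[
 T_g=yK_g+\bar y\,\sW_g(z,I)+R_g=yU_g-(y-\bar y)\sW_g(z,I)+R_g .
\]
This is \eqref{Eq:PP1}. Exchange $z$ and $\bar z$ and subtract; this
gives \eqref{Eq:PP2}, which is the same as \eqref{Eq:K}. By induction on
$2g+|I|$, our $K_g$ vanish for $g<0$ and coincide with those of
Definition \ref{Df:KR}. They are admissible, so the root may be
substituted for a spectator.
\end{proof}

Now let $a$ be a critical point where $x$ has local degree $r\ge2$, and
let $I$ be generic. Take for $\Omega$ a union of small neighbourhoods of
$a$ and of the $z_j$. Let $\mathcal E^{(k)}$ be the coefficient of
$\hbar^k$ in $\hat y^r1-\sum_l\hat y^la_l$, computed with $W^{<k}$ and
$a_l^{<k}$ in place of $W$ and $a_l$. Then \eqref{Eq:Local} gives, for
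$k\ge1$,
\[
 P\,W^{(k)}+\mathcal E^{(k)}=\sum_ly^la_l^{(k)},\qquad
 P=ry^{r-1}-\sum_lly^{l-1}a_l^{(0)}.
\]
This determines the $a_l^{(k)}$ from $W^{(0)},\dots,W^{(k)}$ by Lagrange
interpolation on the fibres of $x$. So $\mathcal E^{(k)}$ is a universal
expression in $W^{<k}$. Near $a$ we have $P=\prod(y-\bar y)$, the product
over the $r-1$ other branches, and $y$ is a local coordinate. Hence
$dx/(xP)$ is holomorphic at $a$. Therefore $\sW_g(z,I)\,dx/x$ has the
same principal part at $a$ as the product of $dx/x$ and
\begin{equation}\label{Eq:Higher}
 -D_I\,\mathcal E^{(2g+|I|)}(z|I)\big/P(z).
\end{equation}

\subsection{The punctures of the curve}

In this subsection $(G,S)$ is regular and $I=(z_1,\dots,z_n)$ is generic.
Fix a small $\eps>0$, and let $\Omega'$ be the union of the disks
$|\log(x/x_j)|<\eps$ around the points $z_j$.

\begin{lemma}\label{Lm:Finite}
For $k\ge2$ and spectators in $\Omega'$, the form $W^{(k)}dx/x$ is
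holomorphic at $z=0$ and at the zeros and poles of $\phi$.
\end{lemma}

\begin{proof}
The series $W$ is divisible by $x$, which settles $z=0$. Let $z_*$ be a
zero or a pole of $\phi$, let $y_*=y(z_*)$, and let $N$ be a small disk
around $z_*$. Denote by $\mathcal O$ the space of families that extend
holomorphically to $N\sqcup\Omega'$. The function $x$ embeds this set in
$\CC P^1$, so $L$ preserves $\mathcal O$. Both $1/Q$ and the vector field
$D$ vanish at $z_*$, and $dx/x$ has a simple pole there. We use
\eqref{Eq:Step} with $W'=W^{<k}$: if $\hat z'$ preserves $\mathcal O$,
then $W^{(k)}$ lies in $\mathcal O$ and vanishes at $z=z_*$.

Let $z_*$ be a zero, so that $x(z_*)=\infty$ and $G=(y-y_*)G_1$ with
$G_1$ holomorphic at $y_*$. By induction $W'\in\mathcal O$ and
$W'|_{z=z_*}=y_*$. By \eqref{Eq:LFam}, $Lf$ vanishes at $z=z_*$ for every
$f\in\mathcal O$. Hence so does $(\hat y'-y_*)f$, and
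$\hat z'=x(\hat y'-y_*)G_1(\hat y')$ preserves $\mathcal O$.

Let $z_*$ be a pole, so that $x(z_*)=0$ and $G=G_1/(y-y_*)$. By
\eqref{Eq:W1}, $W^{(1)}\in\mathcal O$, $W^{(1)}(z_*|\varnothing)=b$ and
$W^{(1)}(z_*|u)=1$. Let $k\ge2$; by induction the higher coefficients of
$W'$ lie in $\mathcal O$ and vanish at $z=z_*$. For the operator
$A=(\hat y'-y_*)\circ x^{-1}$ and $f\in\mathcal O$ we have
\begin{multline*}
 xAf=(W'-y_*-\hbar b)f+\hbar bDf+\hbar\alpha D_uf(z|u,I)\big|_{u=z}\\
 +\hbar\sum_j\frac{x_jf(z|I\setminus z_j)-xf(z_j|I\setminus z_j)}{x-x_j}.
\end{multline*}
This lies in $\mathcal O$. At $z=z_*$ the first and the last terms cancel
and the other two vanish. So $A$ preserves $\mathcal O$. Its leading term
$(y-y_*)/x$ has no zeros, so $A^{-1}$ preserves $\mathcal O$ too, and so
does $\hat z'=A^{-1}G_1(\hat y')$.
\end{proof}

Call $\zeta\in\Sigma$ \emph{good} if $|\log(x(\zeta)/x_j)|\ge3\eps$ for
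all $j$ and all branches of the logarithm.

\begin{lemma}\label{Lm:Infinity}
For $k\ge2$ one has $Q(\zeta)W^{(k)}(\zeta|\,\cdot\,)=O(1)$ as
$\zeta\to\infty$ through good points, locally uniformly in spectators
from $\Omega'$.
\end{lemma}

\begin{proof}
\emph{The case $Q(\infty)=0$.} Here $\gamma=0$, $S=qz$ and
$G=g_\infty y+G_1$, where $G_1$ is rational and, by regularity,
$G_1(\infty)\ne0,\infty$. The functions $Q$ and $\sigma=1-g_\infty qx$
have simple zeros at $\infty$. Define $\mathcal O$ as above, with $N$ a
neighbourhood of $\infty$. Suppose that $\sigma W'\in\mathcal O$ for
$W'=W^{<k}$; this is true for $k=1$. For each pole $\xi$ of $G_1$ the
operator $(\hat y'-\xi)^{-1}=(\sigma\hat y'-\sigma\xi)^{-1}\sigma$
preserves $\mathcal O$. Hence
$S(\hat z')1-W'=qxG_1(\hat y')1-\sigma W'\in\mathcal O$. By
\eqref{Eq:Step}, $QW^{(k)}\in\mathcal O$. This gives both the induction
step and the lemma.

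\emph{Notation for $Q(\infty)\ne0$.} Put $Y=|\zeta|^d$. Let $\rho=Y$ if
$\gamma=0$ and $\rho=1$ if $\gamma=1$, so that $|Q(\zeta)|\asymp Y/\rho$.
Use the coordinate $t=\log(x/x(\zeta))$ near $\zeta$, and let
$N=\{|t|<\eps\}$. From $dz/dt=z/Q$ we get $y-y(\zeta)=O(\eps\rho)$ on
$N$, and $y-y(\zeta)=-t+O(1/Y)$ if $\gamma=1$.

We work with holomorphic families on $N\sqcup\Omega'$; the coordinate $t$
identifies this set with a fixed one. A family is $O(\lambda)$ if each of
its components is, on every compact set, uniformly in large good $\zeta$.
An operator is $O(\lambda)$ if it takes $O(1)$ to $O(\lambda)$. Let
$\chi$ and $\chi'$ be the indicator functions of $N$ and $\Omega'$ in the
root variable. Since $\zeta$ is good, $|x(u)-x(u')|\asymp
\max(1,|x(\zeta)|)$ for $u\in N$, $u'\in\Omega'$. So \eqref{Eq:LFam} and
the Cauchy estimates give
\begin{equation}\label{Eq:Blocks}
 L=O(1),\qquad\chi L\chi'=O(1/|x(\zeta)|),\qquad\chi'L\chi=O(|x(\zeta)|).
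\end{equation}
Write $\chi L\chi=L_N+v$. Here $L_N$ is \eqref{Eq:LFam} with the sum
restricted to spectators in $N$. The family $v$ has one spectator $u$; it
equals $x(u)/(x-x(u))$ for $u\in\Omega'$ and $0$ for $u\in N$.

For $\gamma=0$ put $w=0$ and $\Xi=z/\zeta$. For $\gamma=1$ let $w$ be the
holomorphic family on $N$, divisible by $\hbar$, determined order by
order by
\[
 \Xi1=1,\qquad\text{where }\Xi=e^t\exp(-t+w+\hbar L_N).
\]
Extend it by zero if some spectator lies in $\Omega'$; then still
$\Xi1=1$. In the coordinate $t$ the family $w$ does not depend on
$\zeta$, $S$ or $G_0$. We claim that
\begin{equation}\label{Eq:Claim}
 \chi W=\chi(y+w-\hbar v)+O(\rho/Y),\qquad\chi'W=O(1).
\end{equation}

\emph{Proof of the claim.} It holds modulo $\hbar$; suppose that it holds
modulo $\hbar^k$. Let $W'$ agree with $W$ in the orders less than $k$,
and with $\chi(w-\hbar v)$ in all the others. Then $W'$ satisfies
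\eqref{Eq:Claim}. By \eqref{Eq:Step} it suffices to show that
$S(\hat z')1-W'=O(1)$.

Compute $\hat z'=xG(\hat y')$ by \eqref{Eq:Calc}. The contour consists of
a fixed part $\Gamma'$ around $y(\Omega')$ and a circle $\Gamma$ centred
at $y(\zeta)$, of radius $|y(\zeta)|/2$ if $\gamma=0$ and $1$ if
$\gamma=1$. On $\Gamma$ we have
\[
 G(\xi)=O(|\zeta/x(\zeta)|),\qquad\frac\chi{\xi-y}=O(1/\rho),\qquad
 \frac{\chi'}{\xi-y}=O(1/Y).
\]
On $\Gamma'$ the same three quantities are $O(1)$, $O(1/Y)$ and $O(1)$.
Insert $1=\chi+\chi'$ at every factor $1/(\xi-y)$, and consider a term
containing both $\chi$ and $\chi'$. It contains either the prefactor
$x\chi$ or a factor $\chi'L\chi$, and both are $O(|x(\zeta)|)$. As
$\Gamma$ has length $O(\rho)$, the integral of the term over $\Gamma$ is
$O(|\zeta|/Y)$. Its integral over $\Gamma'$ is $O(1/Y)$, because the
prefactor $x\chi$ always comes with a factor $\chi L\chi'$.

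The terms containing only $\chi'$ give $O(1)$. The terms containing only
$\chi$ give $xG(\chi\hat y'\chi)$, where
$\chi\hat y'\chi=y+w+\hbar L_N+O(\rho/Y)$. This is
$\zeta\Xi+O(|\zeta|/Y)$. Indeed, for $\gamma=0$ each term of
\eqref{Eq:Calc} with $m\ge1$ gains a factor $1/Y$. For $\gamma=1$ use
that $G(y(\zeta)+\eta)=\frac\zeta{x(\zeta)}e^\eta(1+O(1/Y))$ for
$|\eta|=1$. Altogether
\[
 \hat z'=\chi\,\zeta\Xi\,\chi+\chi'\,O(1)\,\chi'+O(|\zeta|^{1-d}).
\]
Since $\deg S=d$, we get $S(\hat z')1=\chi S(\zeta\Xi)1+O(1)$. Now
$S(\zeta\Xi)1$ equals $y$ for $\gamma=0$, and $y(\zeta)=y+O(1)$ for
$\gamma=1$. This proves \eqref{Eq:Claim}.

\emph{The constant term.} The claim implies the lemma, unless $\gamma=1$
and there are no spectators. In that case it gives
$W^{(2g)}(\zeta|\varnothing)=C_g+O(1/Q(\zeta))$, where $C_g$ is the value
of $w^{(2g)}$ at $t=0$. We must show that $C_g=0$ for $g\ge1$. As $C_g$
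does not depend on $S$ and $G_0$, take $S=z$ and $G=e^y$. Then
$\HH=e^{\hbar\Delta}E$, so
$(\hbar\partial_\hbar+\sum kp_k\partial_{p_k})\HH=\hbar\Delta\HH$. Divide
by $\HH$ and take the part linear in $p$. Using $(1-z)D=z\partial_z$ we
get
\begin{multline}\label{Eq:CJ1}
 (2g-1+z\partial_z)F_{g,1}=\frac\alpha2D_{z_1}D_{z_2}F_{g-1,2}\big|_{z_1=z_2=z}\\
 +\frac12\sum_{0<h<g}DF_{h,1}\,DF_{g-h,1}+\frac b2(D-1)DF_{g-1/2,1}.
\end{multline}
By \eqref{Eq:Claim} with $\Omega'=\varnothing$, the right-hand side is
bounded as $z\to\infty$, and $z\partial_zF_{g,1}=-C_gz+O(1)$. So
\eqref{Eq:CJ1} continues $F_{g,1}$ to a meromorphic function on $\CC$,
with its only pole at $1$, such that $(2g-1)F_{g,1}=C_gz+O(1)$.
Differentiation gives $-(2g-1)C_g=C_g$, that is, $C_g=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:TR}]
Write $\sW_g(z,I)\,dx/x=f(z)\,dz$, so that the left-hand side of
\eqref{Eq:TR} is $f(z_0)$. By Theorem \ref{Th:Closed} and Lemma
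\ref{Lm:Finite}, $f$ is meromorphic on $\CC$, and its poles are among the
points $a$ listed in \eqref{Eq:TR}. By Lemma \ref{Lm:Infinity},
$f(z)=O(1/|z|)$ at good points.

There are arbitrarily large circles $|z|=M$ consisting of good points.
For $\gamma=0$ all large points are good. For $\gamma=1$, Jensen's
formula shows that the equations $x=x_j$ have $O(M^d)$ roots with
$|z|\le3M$. A point with $M\le|z|\le2M$ that is not good lies within
$O(\eps M^{1-d})$ of one of them. So the excluded radii in $[M,2M]$ have
measure $O(\eps M)$, which is less than $M$ if $\eps$ is small. The
Cauchy integral over good circles tends to zero, so
\[
 f(z_0)=\sum_a\Res_{z=a}\frac{f(z)\,dz}{z_0-z}.
\]
For $\gamma=0$ the sum is finite. For $\gamma=1$ a large pole $a$ is
surrounded by the loop $|\log(x/x_j)|=4\eps$, which consists of good
points and has length $O(|a|^{1-d})$. So the residue is $O(|a|^{-1-d})$,
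and the series converges absolutely.

Each residue depends only on the principal part of $f\,dz$ at $a$. Take
for $\Omega$ a union of small neighbourhoods of $a,z_1,\dots,z_n$. If $a$
is a simple critical point, then $dx/(x(y-\bar y))$, $U_g$ and $T_g$ are
holomorphic at $a$, and \eqref{Eq:PP1} gives the term of the first sum.
For a critical point of any order use \eqref{Eq:Higher}. If $x(a)=x_j$
and $a\ne z_j$, then $U_g$ and $\sW_g(\bar z,I)$ are holomorphic at $a$,
and \eqref{Eq:PP2} gives the term of the second sum.
\end{proof}

\subsection{Explicit formulas}

Let now $G=e^y$ and $S=z$, so that $x=ze^{-z}$.

\begin{corollary}
For every $g\ge1$ there are polynomials $A_g$ and $B_g$ such that
\[
 H_g(k)=A_g(k)\,\frac{k^k}{k!}+B_g(k)\sum_{i=0}^{k-1}\frac{k^i}{i!}
 \qquad\text{for all }k\ge1.
\]
\end{corollary}

\begin{proof}
By the end of the proof of Lemma \ref{Lm:Infinity}, $F_{g,1}$ is a
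polynomial in $\theta=1/(1-z)$. It vanishes at $\theta=1$. The operator
$D=\theta^2(\theta-1)\,d/d\theta$ raises the degree by $2$, so such
polynomials are spanned by the $D^i(\theta-1)$ and
$D^i(\theta^2-\theta)$. By Lagrange inversion the coefficients of $x^k$
in $\theta-1$ and $\theta^2-\theta$ are $k^k/k!$ and $\sum_{i<k}k^i/i!$,
respectively.
\end{proof}

\begin{example}
By \eqref{Eq:Init}, $F_{1/2,1}=-\frac b2(z+\log(1-z))$. Integrating
\eqref{Eq:CJ1} and its analogue quadratic in $p$, one finds
\begin{align*}
 F_{1,1}&=\frac{z^2\bigl(\alpha(2-z)+b^2(2+3z)\bigr)}{24(1-z)^3},\\
 F_{1/2,2}&=\frac b2\biggl(\frac{x_1+x_2}{(z_1-z_2)(x_1-x_2)}
 -\frac1{(z_1-z_2)^2}\Bigl(\frac{z_2}{1-z_1}+\frac{z_1}{1-z_2}\Bigr)\\
 &\hspace{5cm}+\frac{z_1z_2(1-z_1z_2)}{(1-z_1)^2(1-z_2)^2}\biggr).
\end{align*}
For $b\ne0$ the last function has infinitely many poles in $z_1$, so the
second sum in \eqref{Eq:TR} cannot be dropped. For $b=1$ the first one
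gives
\[
 H_1(k)=\frac{7k+1}{24}\,\frac{k^k}{k!}-\frac13\sum_{i=0}^{k-1}\frac{k^i}{i!},
\]
which counts ribbon decompositions of the torus and the Klein bottle with
one hole. Thus $H_1(2)=\frac14$, $H_1(3)=\frac{31}{24}$, and also
$H_{1/2}(1,1)=\frac16$. By \eqref{Eq:Twisted} this means that
$h^\circ_{3,[2]}=24$, $h^\circ_{4,[3]}=1984$ and $h^\circ_{3,[1,1]}=8$,
in agreement with the expansion of \eqref{Eq:BF}.
\end{example}

\begin{remark}
By \eqref{Eq:Step} all the $\omega_{g,n}$ are polynomials in $b$, so
\eqref{Eq:TR} extends to every complex $b$. Any pair $(G,S)$ becomes
regular after a small shift of the zeros and poles of $G_0$, and the
numbers $H_g$ are polynomials in the Taylor coefficients of $G$. So the
numbers for non-regular pairs are limits of those given by Theorem
\ref{Th:TR}.

Formulas \eqref{Eq:R}--\eqref{Eq:TR} can be written down for other
spectral curves as well. We have proved that they are well defined and
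produce symmetric forms only for the curves \eqref{Eq:Curve}. In
particular, we do not treat the numbers with internal faces, which
\cite{CDO2} covers in degree two.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACEH} A.~Alexandrov, G.~Chapuy, B.~Eynard, J.~Harnad,
\emph{Weighted Hurwitz numbers and topological recursion}, Comm. Math.
Phys. 375 (2020).

\bibitem{BEO} G.~Borot, B.~Eynard, N.~Orantin, \emph{Abstract loop
equations, topological recursion and new applications}, Commun. Number
Theory Phys. 9 (2015).

\bibitem{BM} V.~Bouchard, M.~Mari\~no, \emph{Hurwitz numbers, matrix
models and enumerative geometry}, Proc. Sympos. Pure Math. 78 (2008).

\bibitem{BF} Yu.~Burman, R.~Fesler, \emph{Ribbon decomposition and
twisted Hurwitz numbers}, arXiv:2107.13861.

\bibitem{BF2} Yu.~Burman, R.~Fesler, \emph{Real algebraic curves and
twisted Hurwitz numbers}, arXiv:2403.06171.

\bibitem{BDKS} B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin,
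\emph{Topological recursion for Kadomtsev--Petviashvili tau functions of
hypergeometric type}, J. Lond. Math. Soc. 109 (2024).

\bibitem{CD} G.~Chapuy, M.~Do\l\k ega, \emph{Non-orientable branched
coverings, $b$-Hurwitz numbers, and positivity for multiparametric Jack
expansions}, Adv. Math. 409 (2022), 108645.

\bibitem{CE} L.~Chekhov, B.~Eynard, \emph{Matrix eigenvalue model:
Feynman graph technique for all genera}, J. High Energy Phys. 12 (2006),
026.

\bibitem{CDO1} N.~K.~Chidambaram, M.~Do\l\k ega, K.~Osuga,
\emph{$b$-Hurwitz numbers from Whittaker vectors for
$\mathcal W$-algebras}, arXiv:2401.12814.

\bibitem{CDO2} N.~K.~Chidambaram, M.~Do\l\k ega, K.~Osuga,
\emph{$\mathfrak b$-Hurwitz numbers from refined topological recursion},
Math. Ann. 394 (2026), 103.

\bibitem{EMS} B.~Eynard, M.~Mulase, B.~Safnuk, \emph{The Laplace
transform of the cut-and-join equation and the Bouchard--Mari\~no
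conjecture on Hurwitz numbers}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem{EO} B.~Eynard, N.~Orantin, \emph{Invariants of algebraic curves
and topological expansion}, Commun. Number Theory Phys. 1 (2007),
347--452.

\bibitem{FHKM} R.~Fesler, M.~A.~Hahn, M.~Karev, H.~Markwig, \emph{A
refined twist on Hurwitz numbers}, arXiv:2508.06188.

\bibitem{HM} M.~A.~Hahn, H.~Markwig, \emph{Twisted Hurwitz numbers:
tropical and polynomial structures}, arXiv:2210.00595.

\bibitem{KO} O.~Kidwai, K.~Osuga, \emph{Quantum curves from refined
topological recursion: the genus 0 case}, arXiv:2204.12431.

\bibitem{Mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall
polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{MM} R.~Mickler, A.~Moll, \emph{Spectral theory of the
Nazarov--Sklyanin Lax operator}, SIGMA 19 (2023), 063.

\bibitem{NS} M.~Nazarov, E.~Sklyanin, \emph{Integrable hierarchy of the
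quantum Benjamin--Ono equation}, SIGMA 9 (2013), 078.

\end{thebibliography}

\end{document}
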